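\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,hyperref}

\theoremstyle{remark}
\newtheorem{para}{\bf}[subsection]
\theoremstyle{definition}
\newtheorem{dfn}[para]{Definition}
\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{cor}[para]{Corollary}
\newtheorem{prop}[para]{Proposition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\fro}{{\mathfrak o}}
\newcommand{\frp}{{\mathfrak p}}
\newcommand{\frsl}{{\mathfrak{sl}}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\sC}{{\mathscr C}}
\newcommand{\hU}{{\widehat U}}
\newcommand{\vpi}{\varpi}
\newcommand{\vep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\der}{\partial}
\newcommand{\lra}{\longrightarrow}
\newcommand{\cyc}{{\rm cyc}}
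\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\raggedbottom

\title[A subspace theorem for Iwasawa modules]{A subspace theorem for Iwasawa modules and Selmer groups of symmetric powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and let $M$ be a finitely generated module over the Iwasawa algebra of the first congruence subgroup of ${\rm GL}_2(\Z_p)$. Using arithmetic differential operators on the projective line, we prove a zero estimate for homomorphisms from $M$ to the space of binary forms of large degree $k$. We deduce that the dimension formula predicted by Bloch and Kato for the Selmer groups of $\Sym^kV_pE\,(j)$ holds up to $o(k)$. Here $E$ is an ordinary elliptic curve without complex multiplication satisfying a $\mu=0$ hypothesis, and the weight stays $p$-adically away from a finite set. For $E=X_1(11)$ and $p=5$ the result is unconditional and uniform in all twists $j$, including the central one.
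\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $p$ be an odd prime, put $K=1+pM_2(\Z_p)$, and let $\La=\Z_p[[K]]$. In \cite{HPSS} Huyghe, Patel, Schmidt and Strauch identify central reductions of distribution algebras of congruence subgroups with rings of arithmetic differential operators on flag varieties. One of their aims is to bring the methods of rigid cohomology into $p$-adic representation theory. Rings of this kind also appear in the work of Ardakov and Wadsley \cite{AW13}. Fu \cite{Fu} has used them to bound the multiplicity of $\Sym^k$ in a torsion Iwasawa module for ${\rm SL}_2$, and hence the number of Bianchi modular forms of weight $k$.

\vskip8pt

In arithmetic one often has to count only those vectors of $\Sym^k$ which lie in a given step of a Hodge filtration. The depth of this step is proportional to $k$, so the condition is not expressed by finitely many elements of $\La$ and lies outside the scope of \cite{Fu}. In this paper we treat such conditions. The additional tools come from the theory of $p$-adic differential equations: the estimate of Dwork and Robba, and Frobenius descent.

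\vskip8pt

Let $M$ be a finitely generated $\La$-module. Up to isogeny, this is the dual of an admissible Banach representation of $K$ \cite{ST}. Let $y_1,\ldots,y_r\in M$, and let $x_1,\ldots,x_r\in\Z_p^2$ be primitive vectors. For $k\ge0$ and $w\in\Z_p$ put $V_{k,w}=\Sym^k(\Z_p^2)\otimes\det^{(w-k)/2}$ and
$$\Sol(k,w,m)=\Big\{\varphi\in\Hom_\La(M,V_{k,w})\otimes\Q\ \Big|\ x_i^m \text{ divides }\varphi(y_i)\text{ for all }i\Big\}\;.$$
For $D\in\bbP^1(\F_p)$ let $M_D\subset M$ be the submodule generated by those $y_i$ for which $x_i$ reduces to $D$. Suppose we are given integers $a\ge b\ge 1$ and matrices $B_D\in M_{a\times b}(\Z_p)$ such that
$$Q=\coker\Big(\bigoplus_D M_D^{\,b}\xrightarrow{\ (B_D)\ }M^a\Big)$$
is a torsion $\La$-module. This is a semistability condition, and it does not involve $k$. Our first main result is

\vskip8pt

{\bf Theorem 1} (cf. \ref{thm-subspace}){\bf .} {\it There is a finite set $\Sigma\subset\Z_p$ such that
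$$\dim\Sol(k,w,m)=o(k)\qquad(k\to\infty)\;,$$
uniformly for $m\ge\frac ba k$ and for $w$ in a compact subset of $\Z_p\setminus\Sigma$.}

\vskip8pt

If $M$ is free of rank $\frac ba r$, a count of equations shows that the ratio $\frac ba$ cannot be lowered. If in addition the $y_i$ have coordinates in $\Z_p$, the theorem follows from the Wronskian argument of H.~Cartan \cite{Cartan}, that is, from the subspace theorem for the rational function field. In general the coordinates are measures on $K$. They commute neither with each other nor with differentiation.

\vskip8pt

Our main application concerns Selmer groups. Let $E$ be an elliptic curve over a number field $F_0$, without complex multiplication and with good ordinary reduction above $p$. Put $V=V_pE$ and $F_\infty=F_0(E[p^\infty])$. The representation $\Sym^kV(j)$ is pure of weight $-w$, where $w=k+2j$. The conjectures of Beilinson and Bloch--Kato \cite{BK,FPR} predict that its Selmer group $H^1_f$ vanishes for $w\le0$. By duality its dimension should then be $\frac12[F_0:\Q]\min(k,w)+O(1)$ for $w\ge2$. We consider the following hypothesis, which involves only the curve $E$ itself.

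\vskip8pt

$(\mu)$ {\it There is a finite extension $F'\subset F_\infty$ of $F_0$ such that $\Gal(F_\infty/F')$ is pro-$p$ and the $p^\infty$-Selmer group of $E$ over the cyclotomic $\Z_p$-extension of $F'$ is cotorsion with $\mu$-invariant zero.}

\vskip8pt

{\bf Theorem 2} (cf. \ref{thm-selmer}){\bf .} {\it Assume $(\mu)$. There is a finite set $\Sigma_E\subset\Z_p$ such that
$$\dim H^1_f\big(F_0,\Sym^kV(j)\big)=\frac{[F_0:\Q]}{2}\,\min\big(k,\max(0,k+2j)\big)+o(k)\;,$$
uniformly for all $j\in\Z$ with $k+2j$ in a compact subset of $\Z_p\setminus\Sigma_E$.}

\vskip8pt

For $p=5$ the conclusion holds for infinitely many elliptic curves over $\Q$, cf. \ref{family}. In a final section we also show that the exceptional set can be empty.

\vskip8pt

{\bf Theorem 3} (cf. \ref{thm-eleven}){\bf .} {\it For $E=X_1(11)$, $F_0=\Q$ and $p=5$, the formula of Theorem 2 holds uniformly for all $j\in\Z$. In particular, the central Selmer groups $H^1_f(\Q,\Sym^{2n+1}V(-n))$ have dimension $o(n)$.}

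\vskip8pt

The vanishing of these Selmer groups has been studied for small $k$ by means of Euler systems, beginning with Kato \cite{Kato}. For $w=0$ and totally real $F_0$ it was proved for all even $k$ by Newton and Thorne \cite{NT}. For the other twists with $|w|<k$, where the local condition at $p$ is neither zero nor everything, we know of no earlier asymptotic improvement on the trivial bound $O(k)$. The use of Iwasawa modules for asymptotic bounds on Selmer groups goes back to Harris \cite{Harris} and, for growing weights in the case of complex multiplication, to Coates and Kim \cite{CK}. The passage from $(\mu)$ to the extension $F_\infty$ follows Coates and Howson \cite{CH}.

\vskip8pt

Our results fall short of the Bloch--Kato conjecture in three ways. They are asymptotic and give no new vanishing for an individual pair $(k,j)$. The term $o(k)$ is not made effective. Finally, $(\mu)$ is a genuine hypothesis, which we verify only in the examples of section \ref{examples}.

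\vskip8pt

The proof of Theorem 1 compares the given problem with an auxiliary one, in which the coefficients act on a separate module and therefore commute with differentiation. In section \ref{wronskians} we solve the auxiliary problem over a valued skew field, with a logarithmic loss of precision. Frobenius descent reduces it to bounded $k$, which makes the denominators independent of $k$. On the other hand, a large space $\Sol(k,w,m)$ produces, by differentiation, many auxiliary solutions. The idea of absorbing variable coefficients in a large, almost invariant space is that of Osgood and Steinmetz in Nevanlinna theory \cite{Osgood,Steinmetz}. From \cite{HPSS} we use the rings with congruence level, but not the affinity theorem.

\vskip8pt

{\it Notation.} We have $K=K'\times Z$, where $K'=K\cap{\rm SL}_2(\Z_p)$ and $Z=1+p\Z_p$ is the group of scalars. We put $\fro=\Z_p[\vpi]$ with $\vpi^3=p$. Valuations $v$ are normalized by $v(\vpi)=1$, and $\ell$ denotes the length of an $\fro$-module. Unadorned tensor products of $\Z_p$-modules are over $\Z_p$. Modules are left modules unless stated otherwise. A discrete module over an Iwasawa algebra is called cotorsion if its Pontryagin dual is finitely generated and torsion.

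\section{Differential operators of congruence level one}\label{rings}

\subsection{Binary forms}

\begin{para}\label{forms} {\it Osculating flags.} Let $X,Y$ be the standard basis of $\Z_p^2$. Setting $z=X/Y$ we identify $V_k=\Sym^k(\Z_p^2)$ with the module $\Z_p[z]_{\le k}$ of polynomials of degree at most $k$. An element $g=\left(\begin{smallmatrix}\alpha&\beta\\ \gamma&\delta\end{smallmatrix}\right)$ of $K'$ acts by
$$(gu)(z)=(\beta z+\delta)^k\,u\Big(\frac{\alpha z+\gamma}{\beta z+\delta}\Big)\;,$$
and the standard basis $e,h,f$ of $\frsl_2$ acts by $kz-z^2\der$, $2z\der-k$ and $\der$. On $V_{k,w}$ a scalar $t\in Z$ acts by $t^w$.

For a primitive vector $x$ we put $\Fil^m_x=x^mV_{k-m}$. This is a direct summand of $V_k$, and it is zero for $m>k$. For $D\in\bbP^1(\F_p)$ we write $\Fil^m_D=\Fil^m_{x_D}$, where $x_D$ is the representative of $D$ of the form $X-c_DY$ with $c_D\in\{0,\ldots,p-1\}$, or $x_\infty=Y$. Thus $\Fil^m_\infty=\Z_p[z]_{\le k-m}$. The Leibniz rule and the binomial theorem give:

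\vskip5pt

(i) $\frsl_2(\Z_p)\cdot\Fil^m_x\subset\Fil^{m-1}_x$;

(ii) if $x$ reduces to $D$, then $\Fil^m_x\subset\Fil^{m-L}_D+p^LV_k$ for $0\le L\le m$.
\end{para}

\subsection{The rings \texorpdfstring{$\hU$, $A_L$ and $\cO$}{}}

In this subsection we fix $\kappa,\omega\in\Z_p$.

\begin{para}\label{Uhat} {\it The ring $\hU$.} Let $\Omega=h^2+2ef+2fe$. We denote by $\hU$ the $p$-adic completion of the quotient of the enveloping algebra $U(\vpi\,\frsl_2(\fro))$ by the central element $\vpi^2(\Omega-\kappa(\kappa+2))$. For $\kappa=0$, the ring $\hU\otimes\Q$ is the ring of global operators on $\bbP^1_\fro$ of level zero and congruence level one from \cite{HPSS}. The ring $\hU$ is $\vpi$-torsion free, and
$$\hU/\vpi\hU=\F_p[e,h,f]/(h^2+4ef)$$
is the coordinate ring of the nilpotent cone. Hence $\hU$ is a noetherian domain and its $\vpi$-adic order $v$ is a valuation.

Since $v(\vpi^{2n}/n!)\ge n/2$, the series $\exp(p\xi)=\sum_n\frac{\vpi^{2n}}{n!}(\vpi\xi)^n$ converges in $\hU$ for $\xi\in\frsl_2(\Z_p)$. This defines a continuous homomorphism $K'\to1+\vpi\hU$. Sending $t\in Z$ to $t^\omega$, we obtain a ring homomorphism $\La\to\hU$.
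\end{para}

The next lemma is a variant of the faithfulness theorem of \cite{AW14}. In our case it has a short proof.

\begin{lemma}\label{faithful} The homomorphism $\Z_p[[K']]\to\hU$ is injective.
\end{lemma}

\begin{proof} The formulas of \ref{forms}, with $\kappa$ in place of $k$, define an action of $\hU$ on the Tate algebra $\fro\langle z\rangle$ and describe the resulting action of $K'$. Let $\lambda$ be a measure in the kernel. Applying it to $z^n$ and evaluating at $z=\vpi$ gives
$$\int_{K'}(\beta\vpi+\delta)^\kappa\,\psi(g)^n\,d\lambda(g)=0\quad\text{for all }n\ge0\;,\qquad\psi(g)=\frac{\alpha\vpi+\gamma}{\beta\vpi+\delta}\;.$$
As $\vpi$ has degree $3$ over $\Q_p$, only scalar matrices fix it. Thus $\psi$ is injective on $K'$. By the $p$-adic Weierstrass theorem \cite{Kap}, the polynomials in $\psi$ are dense in the space of continuous $\Q_p(\vpi)$-valued functions on $K'$. Since $(\beta\vpi+\delta)^\kappa$ is a unit, $\lambda=0$.
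\end{proof}

\begin{para}\label{AL} {\it Finite quotients.} Let $\mathfrak n\subset\hU$ be the two-sided ideal generated by $\vpi e,\vpi h,\vpi f$. For $L\ge1$ put
$$A_L=\hU/(p^L\hU+\mathfrak n^{3L})\;.$$
This ring is spanned over $\fro$ by the products of fewer than $3L$ of the generators. If $k\equiv\kappa$ and $w\equiv\omega$ modulo $p^L$, then the action of $\La$ on $V_{k,w}\otimes\fro/p^L$ comes from an action of $A_L$.

The ring $A_L/\vpi$ is the quotient of the coordinate ring of the cone by the $3L$-th power of the ideal of the vertex. Therefore
$$\ell(A_L/\vpi)=9L^2\;,\qquad\ell\big(A_L/(\vpi A_L+A_Ld)\big)\le C_d\,L$$
for every $d\in\hU\setminus\vpi\hU$, with $C_d$ independent of $L$. The second estimate holds because $d$ cuts out a subscheme of dimension at most one of the cone.
\end{para}

\begin{para}\label{valring} {\it The valuation ring $\cO$.} Let $\cK$ be the skew field of fractions of $\hU$, and let $\cO\subset\cK$ be the valuation ring of $v$. Since $\vpi$ is central, every element of $\cO$ is a fraction with denominator in $\hU\setminus\vpi\hU$. So $\cO$ is the Ore localization of $\hU$ at this set. Its residue field $\cO/\vpi$ is commutative.

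Matrices over $\cO$ have a Smith normal form, as one sees by pivoting on an entry of least valuation. In particular, every finitely generated $\cO$-module is a direct sum of modules of the form $\cO$ and $\cO/\vpi^n$.
\end{para}

\section{Wronskians over a valued skew field}\label{wronskians}

\subsection{The estimate of Dwork and Robba}

\begin{para}\label{dets} {\it Determinants.} Let $\cK[z]$ be the polynomial ring in a central variable and $\cK(z)$ its skew field of fractions. We extend $v$ to $\cK(z)$ as the Gauss valuation.

Let $u$ be a real valuation on $\cK(z)$, and let $(m_{ij})$ be an invertible matrix. Then $u$ has a well-defined value on the Dieudonn\'e determinant of $(m_{ij})$, and
\begin{equation}\label{hadamard}
u(\det(m_{ij}))\ge\sum_i\min_j u(m_{ij})\;.
\end{equation}
Indeed, after dividing each row by an entry of least valuation, the matrix can be triangulated over the valuation ring of $u$. If the entries lie in $\cK[z]$, then Euclidean division shows that the determinant is represented by an element of $\cK[z]$.

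For $e_1,\ldots,e_n\in\cK(z)$ let $\Wr(e_1,\ldots,e_n)$ be the matrix whose $i$-th row is $(e_i,e_i',\ldots,e_i^{(n-1)})$. Multiplying all $e_i$ on the right by some $g$ multiplies this matrix on the right by a triangular matrix with diagonal entries $g$.
\end{para}

The following is a noncommutative version of the bound in \cite{DR}.

\begin{lemma}\label{DR} Let $k\ge2$, and let $e_1,\ldots,e_n\in\cO[z]_{\le k}$ be linearly independent modulo $\vpi$. Then $\Wr(e_1,\ldots,e_n)$ is invertible over $\cK(z)$, and
$$v(\det\Wr(e_1,\ldots,e_n))\le C_n\log k$$
with a constant $C_n$ depending only on $n$.
\end{lemma}

\begin{proof} We use induction on $n$, the case $n=1$ being clear. Put $f_i=e_ie_1^{-1}$. As $f_1=1$ and $v(e_1)=0$, it suffices to treat $\Wr(f_2',\ldots,f_n')$.

Let $f=\sum_{i\ge2}c_if_i$ with $c_i\in\cO$ not all divisible by $\vpi$. We claim that
$$0\le v(f')\le3\log_pk\;.$$
We expand $f$ in $\varprojlim_N(\cO/\vpi^N)((z))$. In this ring every polynomial of valuation zero is invertible, and $v$ is the $\vpi$-adic order. The reduction $\bar f$ is a non-constant quotient of two polynomials of degree at most $k$. If $c$ is its constant coefficient, then $\bar f-c$ has $z$-adic order $j$ with $0<|j|\le k$. So one coefficient of $f'$ is $j$ times a unit. This proves the claim.

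Counting dimensions over $\cK$, we find $s,t\in\cK[z]_{\le k}$ with $e_1s=e_1't$ and $t\ne0$. We may assume $v(t)=0$. Then
$$f_i'\,e_1t=(e_i'-e_ie_1^{-1}e_1')\,t=e_i't-e_is\ \in\ \cO[z]_{\le2k}\;.$$
By the claim and the Smith normal form, a matrix in ${\rm GL}_{n-1}(\cO)$ transforms these $n-1$ polynomials into $\vpi^{a_i}\tilde e_i$, where $a_i\le3\log_pk$ and the $\tilde e_i$ are independent modulo $\vpi$. The valuation in question is therefore at most $3(n-1)\log_pk+C_{n-1}\log(2k)$.
\end{proof}

\subsection{The auxiliary modules \texorpdfstring{$\sC_{k,m}$}{}}

\begin{dfn}\label{defC} Let $N$ be a module over a $\Z_p$-algebra, with submodules $N_D$ for $D\in\bbP^1(\F_p)$. We put
$$\sC_{k,m}(N)=(N\otimes V_k^*)\Big/\sum_DN_D\otimes(\Fil^m_D)^\perp\;,$$
where the algebra acts on the first factor only.
\end{dfn}

A linear map $\sC_{k,m}(N)\to N'$ is the same as a linear map $\varphi:N\to N'\otimes V_k$ with $\varphi(N_D)\subset N'\otimes\Fil^m_D$ for all $D$. The construction commutes with extension of scalars, if $N_D$ is replaced by the submodule generated by its image. Moreover, $\sC_{k,m+1}(N)$ is a quotient of $\sC_{k,m}(N)$.

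From now on we fix $a\ge b\ge1$ and matrices $B_D\in M_{a\times b}(\Z_p)$, and we put $\sigma=b/a$.

\begin{prop}\label{cartan} Let $N$ be a finitely generated $\cO$-module with submodules $N_D$ such that $(B_D):\bigoplus_DN_D^b\to N^a$ has torsion cokernel. For every $\vep>0$ there is a constant $C$ such that $\sC_{k,m}(N)$ is killed by $p^{\lceil C\log k\rceil}$ whenever $k\ge C$ and $m\ge(\sigma+\vep)k$.
\end{prop}

\begin{proof} All implied constants may depend on $N$, the $N_D$, the $B_D$ and $\vep$. We may assume $m=\lceil(\sigma+\vep)k\rceil$. Choose $c$ such that $\vpi^c$ kills the cokernel and the torsion submodule of $N$. Suppose that $\cO/\vpi^{T+c}$ is a quotient of $\sC_{k,m}(N)$, with $T\ge1$. It suffices to show that $T=O(\log k)$.

\vskip5pt

{\it Step 1: a lift.} The corresponding map $N\to(\cO/\vpi^T)[z]_{\le k}$ kills the torsion of $N$ and is nonzero modulo $\vpi$. So we may assume that $N$ is free, of rank $h\ge1$, and lift the map to $\varphi:N\to\cO[z]_{\le k}$. Choose a basis $b_1,\ldots,b_h$ of $N$ with
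$$\varphi(b_i)=\vpi^{a_i}e_i\;,\qquad0=a_1\le a_2\le\ldots\le a_h\le a_{h+1}=\infty\;,$$
where the $e_i$ with $a_i<\infty$ are independent modulo $\vpi$. Fix $n\le h$ with $a_n<T$, and put $T'=\min(a_{n+1},T)$. We will show
\begin{equation}\label{gap}
T'=O(a_n+\log k)\;.
\end{equation}
Applying this at most $h$ times gives $T=O(\log k)$. In proving (\ref{gap}) we may assume $T'>c$.

\vskip5pt

{\it Step 2: vectors of high order.} Let $N'$ be the quotient of $N$ by $b_{n+1},\ldots,b_h$, and let $N'_D$ be the image of $N_D$. Let $\psi:N'\to\cO[z]_{\le k}$ send $b_i$ to $\varphi(b_i)$ for $i\le n$. Modulo $\vpi^{T'}$ it maps $N'_D$ into $\cO\otimes\Fil^m_D$.

Let $h_D$ be the number of elementary divisors of $N'_D\subset N'$ of valuation at most $c$. The image of $\bigoplus_D(N_D')^b$ in $(N'/\vpi^{c+1})^a$ is generated by $b\sum h_D$ elements. It contains $(\vpi^cN'/\vpi^{c+1})^a$, which needs $an$ generators. Hence
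\begin{equation}\label{semistable}
\sum_Dh_D\ge n/\sigma\;.
\end{equation}
For each $D$ there is a basis of $N'$ whose first $h_D$ members are mapped by $\psi$ into $\cO\otimes\Fil^m_D$ modulo $\vpi^{T'-c}$.

\vskip5pt

{\it Step 3: zeros of the Wronskian.} Let $\Delta\in\cK[z]$ represent the determinant of $\Wr(\psi(b_1),\ldots,\psi(b_n))$. By \ref{DR} we have $\Delta\ne0$ and $v(\Delta)=O(a_n+\log k)$. By (\ref{hadamard}), applied to $u=-\deg$, we have $\deg\Delta\le nk$. We regard the reduction of $\vpi^{-v(\Delta)}\Delta$ as a binary form of degree $nk$ and denote its order of vanishing at $D$ by $\mu_D$. Then $\sum_D\mu_D\le nk$.

Put $t=(T'-c)/m$. For $D\ne\infty$ consider the valuation
$$u_D\Big(\sum_i\lambda_i(z-c_D)^i\Big)=\min_i\,(v(\lambda_i)+ti)\;.$$
Clearly $u_D(\Delta)\le v(\Delta)+t\mu_D$. A change of basis of $N'$ does not alter $u_D(\Delta)$, so we may use the basis from Step 2. The entries of the first $h_D$ rows of the Wronskian then satisfy $u_D\ge t(m-n)$, and all other entries satisfy $u_D\ge0$. Now (\ref{hadamard}) yields
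$$\mu_D\ge h_D(m-n)-v(\Delta)/t\;.$$
The same inequality holds for $D=\infty$. To see this, use $u_\infty(\sum\lambda_iz^i)=\min(v(\lambda_i)-ti)$. The first $h_\infty$ rows have $u_\infty\ge-t(k-m)$, the others have $u_\infty\ge-tk$, and $u_\infty(\Delta)\le v(\Delta)-t(nk-\mu_\infty)$.

Summing over $D$ and using (\ref{semistable}), we get
$$\frac{(p+1)\,m\,v(\Delta)}{T'-c}\ \ge\ \frac n\sigma(m-n)-nk\ \ge\ \vep k-h$$
for $k\ge h/\vep$. For $k\ge2h/\vep$ this gives $T'-c=O(v(\Delta))$, and (\ref{gap}) follows.
\end{proof}

\section{The subspace theorem}\label{subspace}

\subsection{Statement}

\begin{para}\label{data} Let $M$, $y_i$, $x_i$, $M_D$ and $\Sol(k,w,m)$ be as in the introduction, and assume that $Q=\coker(\bigoplus_DM_D^b\to M^a)$ is a torsion $\La$-module. For $\omega\in\Z_p$ let $Q_\omega$ be the largest quotient of $Q$ on which every $t\in Z$ acts by $t^\omega$. We put
$$\Sigma=\{\omega\in\Z_p\mid Q_\omega\text{ is not a torsion }\Z_p[[K']]\text{-module}\}\;.$$
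This set is finite. Indeed, each generator of $Q$ is killed by a nonzero element of $\La=\Z_p[[K']]\,\widehat\otimes\,\Z_p[[Z]]$. Such an element has a nonzero coefficient in $\Z_p[[Z]]$, and by Weierstrass preparation this coefficient vanishes at only finitely many characters of $Z$.
\end{para}

\begin{thm}\label{thm-subspace} Let $\mathcal W$ be a compact subset of $\Z_p\setminus\Sigma$. Then
$$\sup_{w\in\mathcal W,\ m\ge\sigma k}\dim\Sol(k,w,m)=o(k)\;.$$
\end{thm}

In the next two subsections we fix $\kappa\in\Z_p$ and $\omega\in\Z_p\setminus\Sigma$, and we use the corresponding rings $\hU$, $A_L$ and $\cO$. We let $g\ge1$ be such that $M$ is generated by $g$ elements, and we abbreviate $\sC_{k,m}=\hU\otimes_\La\sC_{k,m}(M)$. By \ref{faithful} we have $\cK\otimes_\La Q=0$. Hence \ref{cartan} applies to $N=\cO\otimes_\La M$.

\subsection{Frobenius descent and an upper bound}

The following lemma is an elementary form of Berthelot's Frobenius descent \cite{Ber}.

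\begin{lemma}\label{frobenius} Let $q$ be a power of $p$ and $T\ge1$. Put $k_0=\lfloor k/q\rfloor$, and let $0\le m_0\le\lfloor m/q\rfloor-T$. Then $\sC_{k,m}/p^T$ is a quotient of $\sC_{k_0,m_0}^{\,q}$.
\end{lemma}

\begin{proof} Write $u\in V_k$ as $\sum_{i<q}z^iu_i(z^q)$. The map $u\mapsto(u_i)$ is a split injection $V_k\to V_{k_0}^{\,q}$. By duality it suffices to show that, modulo $p^T$, it sends $\Fil^m_D$ into $(\Fil_D^{m_0})^q$.

For $D=\infty$ this follows from $\lfloor(k-m)/q\rfloor\le k_0-\lfloor m/q\rfloor$. For $D\ne\infty$ we have $(z-c_D)^q\equiv z^q-c_D$ modulo $p$. So $(z-c_D)^{q(m_0+T)}$ is divisible by $(z^q-c_D)^{m_0}$ modulo $p^T$. If $u\in\Fil^m_D$, then every $u_i$ is therefore divisible by the monic polynomial $(z-c_D)^{m_0}$ modulo $p^T$.
\end{proof}

\begin{prop}\label{upper} Let $\vep,\eta>0$. There are $L_0$ and $k_1$ such that
$$\ell(A_L\otimes_{\hU}\sC_{k,m})\le\eta L^3k$$
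for all $L\ge L_0$, $k\ge k_1$ and $m\ge(\sigma+\vep)k$.
\end{prop}

\begin{proof} Let $C$ be the constant of \ref{cartan} for $\vep/2$. Let $k_1\ge C$ be a large integer, to be fixed below, and put
$$T=\lfloor\vep k_1/4\rfloor\;,\qquad T_0=\lceil C\log(pk_1)\rceil\;.$$
Given $k\ge k_1$, choose a power $q$ of $p$ such that $k_0=\lfloor k/q\rfloor$ satisfies $k_1\le k_0<pk_1$. Put $m_0=\lceil(\sigma+\vep/2)k_0\rceil$. If $k_1\ge8/\vep$, then $m_0\le\lfloor m/q\rfloor-T$, so that \ref{frobenius} applies.

Only finitely many modules $\sC_{k_0,m_0}$ occur in this way, and each has $g(k_0+1)$ generators. By \ref{cartan} and \ref{valring}, each generator is killed by an element $p^{T_0}d$ with $d\in\hU\setminus\vpi\hU$. Let $C'$ be the maximum of the constants $C_d$ of \ref{AL} for these finitely many $d$. It depends on $k_1$, but not on $k$ or $L$.

For $L\ge T$, the right module $A_L$ is a successive extension of at most $2L/T$ modules $B=p^{iT}A_L/p^{(i+1)T}A_L$. Each $B$ is a quotient of $A_L/p^T$. By \ref{AL},
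$$\ell(B/Bp^{T_0}d)\le\ell(B/p^{T_0}B)+\ell(B/Bd)\le27\,T_0L^2+3\,TC'L\;.$$
By \ref{frobenius}, $B\otimes_\hU\sC_{k,m}$ is a quotient of a direct sum of $qg(k_0+1)\le2gk$ modules of the form $B/Bp^{T_0}d$. Right exactness of the tensor product now gives
$$\ell(A_L\otimes_\hU\sC_{k,m})\le gk\,\Big(108\,\frac{T_0}{T}\,L^3+12\,C'L^2\Big)\;.$$
Since $T_0/T\to0$ as $k_1\to\infty$, it remains to choose first $k_1$ and then $L_0$ large enough.
\end{proof}

\subsection{A lower bound}

\begin{lemma}\label{point} Let $\bar S\subset\F_p[z]_{\le k}$ be a subspace of dimension $s$, and let $q\le k$ be a power of $p$. There is $\bar\xi\in\overline{\F}_p$ such that the image of $\bar S$ in $\overline{\F}_p[z]/(z-\bar\xi)^q$ spans a subspace of dimension at least $sq/2k$.
\end{lemma}

\begin{proof} Put $y=z^q$ and use the basis $1,z,\ldots,z^{q-1}$ of $\F_p[z]$ over $\F_p[y]$. Let $\rho$ be the dimension of the $\F_p(y)$-span of $\bar S$. The projection of this span to $\rho$ suitable coordinates is injective. The coordinates of elements of $\bar S$ have degree at most $k/q$ in $y$. So $s\le\rho(k/q+1)\le2\rho k/q$. Since $(z-\bar\xi)^q=y-\bar\xi^{\,q}$, it suffices to choose $\bar\xi$ such that a nonzero minor of size $\rho$ does not vanish at $\bar\xi^{\,q}$.
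\end{proof}

\begin{prop}\label{lower} Let $\vep>0$ and $L\ge1$. Assume $k\equiv\kappa$ and $w\equiv\omega$ modulo $p^L$, as well as $k\ge p^L$ and $m\ge4L+p^L$. Put
$$k'=k+\lfloor\vep k\rfloor\;,\qquad m'=m-4L-p^L\;,\qquad n=\Big\lfloor\frac{\vep L}{7g}\Big\rfloor\;.$$
If $\dim\Sol(k,w,m)\ge\vep k$, then $\ell(A_L\otimes_\hU\sC_{k',m'})\ge\vep k\,n^3$.
\end{prop}

\begin{proof} Put $q=p^L$. We may assume $n\ge1$. The hypothesis forces $\vep\le2g$, so $n<q$.

Let $S=\Sol(k,w,m)\cap\Hom_\La(M,V_{k,w})$. Evaluation at the generators of $M$ embeds $S/p$ in $(V_k/p)^g$. So there is a generator $y$ of $M$ such that the $\varphi(y)$, $\varphi\in S$, span a subspace of $V_k/p$ of dimension at least $\vep k/g$. Choose $\bar\xi$ for this subspace by \ref{point}, and lift it to an element $\xi$ of a finite unramified extension $\fro'$ of $\fro$. We extend all scalars to $\fro'$ without changing the notation, and we measure lengths over $\fro'$.

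\vskip5pt

{\it Step 1: auxiliary solutions.} The $\fro'/p^L$-dual of $A_L\otimes_\hU\sC_{k',m'}$ is the module $\mathcal H$ of all $\fro'$-linear maps
$$\Phi:A_L\otimes_\La M\lra(\fro'/p^L)[z]_{\le k'}$$
which send the image of $A_L\otimes_\La M_D$ into $\Fil^{m'}_D$ for every $D$. So we have to bound $\ell(\mathcal H)$ from below.

For $\varphi\in S$ define $\Psi_\varphi(P\otimes y')=P\varphi(y')$, using the action of $A_L$ from \ref{AL}. By \ref{forms}, the map $\Psi_\varphi$ sends $A_L\otimes_\La M_D$ into $\Fil_D^{m-4L}$. Let $\der^{[l]}=\der^l/l!$. It follows that $\mathcal H$ contains the maps
$$(z-\xi)^\nu\,\der^{[l]}\circ\Psi_\varphi\qquad(\varphi\in S\;,\ 0\le l<q\;,\ 0\le\nu\le\vep k)\;.$$

For $P\in A_L$ let $\lambda_{\varphi,l}(P)$ be the coefficient of $(z-\xi)^l$ in $P\varphi(y)$. Let $\mathcal N$ be the module of linear forms on $A_L$ generated by the $\lambda_{\varphi,l}$ with $\varphi\in S$ and $l<q$. Let $\mathcal H_\nu\subset\mathcal H$ be generated by the above maps with exponent at least $\nu$. Taking the coefficient of $(z-\xi)^\nu$ in $\Phi(P\otimes y)$ defines a surjection $\mathcal H_\nu/\mathcal H_{\nu+1}\to\mathcal N$. Thus $\ell(\mathcal H)\ge\vep k\,\ell(\mathcal N)$, and it remains to prove $\ell(\mathcal N)\ge n^3$.

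\vskip5pt

{\it Step 2: a family of operators.} Put $\theta=(z-\xi)\der$. The operators $\vpi\der$ and $\vpi\theta$ are induced by elements of $A_L$. Consider the operators
$$P=\sum_{0\le i,j<n}c_{ij}\,(\vpi\theta)^i(\vpi\der)^j\;,$$
where the $c_{ij}$ run through a set of representatives for $\fro'/\vpi^n$. It suffices to show that $\mathcal N$ separates the different families $(c_{ij})$, since these then inject into the dual of $\mathcal N$.

So let $P$ be the difference of the operators given by two distinct families. It has the same shape, its coefficients $c_{ij}$ are not all zero, and the nonzero ones have valuation less than $n$. For $u=\sum u_l(z-\xi)^l$, the coefficient of $(z-\xi)^l$ in $Pu$ is
$$\sum_{j<n}\gamma_j(l)\,u_{l+j}\;,\qquad\gamma_j(l)=\vpi^j\,(l+1)\cdots(l+j)\sum_{i<n}c_{ij}\vpi^il^i\;.$$
Let $\gamma=\gamma_{j_0}$ be the first of these polynomials which is nonzero. It has degree less than $2n$ and Gauss valuation less than $3n$.

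For an integral element $\alpha$ of $\overline{\Q}_p$, the mean of $v(l-\alpha)$ over $l\in\Z_p$ is at most $3/(p-1)$. Factoring $\gamma$, we see that the mean of $v(\gamma(l))$ is at most $6n$. The function $\min(v(\gamma(l)),3L)$ has period $q$. Therefore
$$\sum_{0\le l<q}\min\big(v(\gamma(l)),3L\big)\le6nq\;.$$

\vskip5pt

{\it Step 3: separation.} Suppose that $\mathcal N$ kills $P$. For each $\varphi\in S$, the first $q$ Taylor coefficients $u_0,\ldots,u_{q-1}$ of $\varphi(y)$ then solve the system
$$\sum_{j\ge j_0}\gamma_j(l)\,u_{l+j}\equiv0\pmod{p^L}\qquad(0\le l<q-n)\;.$$
Apart from $n$ of the variables, this system is triangular with diagonal entries $\gamma(l)$. So its module of solutions has length at most $3Ln+6nq\le9nq$.

By the choice of $\xi$, this module contains a free $\fro'/p^L$-module of rank at least $\vep q/2g$. Hence $3L\vep q/2g\le9nq$, that is, $n\ge\vep L/6g$. This contradicts the definition of $n$.
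\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of \ref{thm-subspace}] Suppose there are $\delta>0$ and a sequence of triples $(k,w,m)$ with $k\to\infty$, $w\in\mathcal W$, $m\ge\sigma k$ and $\dim\Sol(k,w,m)\ge\delta k$. Passing to a subsequence, we may assume that $(k,w)$ converges in $\Z_p^2$ to some $(\kappa,\omega)$. Then $\omega\notin\Sigma$.

Increasing $m$ by one imposes at most $r$ linear conditions. So if $\vep>0$ is small enough, we may replace $m$ by $\lceil(\sigma+2\vep)(1+\vep)k\rceil$ and still have $\dim\Sol(k,w,m)\ge\vep k$ for large $k$.

Put $\eta=\vep\,(\vep/8g)^3$. Fix $L\ge L_0$, with $L_0$ as in \ref{upper}, such that $\lfloor\vep L/7g\rfloor>\vep L/8g$. For all large $k$ in the sequence, the hypotheses of \ref{lower} hold and $m'\ge(\sigma+\vep)k'$. Then \ref{lower} gives
$$\ell(A_L\otimes_\hU\sC_{k',m'})>\eta L^3k\;.$$
Here we take $L_0$ to be the constant of \ref{upper} for $\vep$ and $\eta/(1+\vep)$. Since $k'\le(1+\vep)k$, that proposition bounds the same length by $\eta L^3k$. This is a contradiction.
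\end{proof}

\section{Selmer groups of symmetric powers}\label{selmer}

Let $E/F_0$, $V$ and $F_\infty$ be as in the introduction. Let $S$ be a finite set of places of $F_0$ containing those above $p$ and $\infty$ and those of bad reduction. Let $F_S$ be the maximal extension of $F_0$ unramified outside $S$.

Put $F=F_0(E[p])$ and $\cG=\Gal(F_S/F)$. A basis of $T_pE$ identifies $G=\Gal(F_\infty/F)$ with a subgroup of $K$, which is open by Serre's theorem \cite{Serre}. We denote by $P_\infty$ the fixed field of $G\cap Z$.

\subsection{Residual Selmer groups}

\begin{dfn} For a subfield $\mathcal F$ of $F_S$ containing $F_0$ we put
$$R(\mathcal F)=\ker\Big(H^1(F_S/\mathcal F,E[p])\lra\prod_{\frp\mid p}H^1(\mathcal F_\frp,\widetilde E_\frp[p])\Big)\;,$$
where $\widetilde E_\frp$ is the reduction of $E$ at $\frp$.
\end{dfn}

The following facts are well known, cf. \cite{CH,GV}.

\begin{lemma}\label{residual} Let $F'\subset F_\infty$ be a finite extension of $F_0$ such that $\Gal(F_\infty/F')$ is pro-$p$.

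\vskip5pt

(i) If $\Sel_{p^\infty}(E/F'^{\,\cyc})$ is cotorsion with $\mu$-invariant zero, then $R(F'^{\,\cyc})$ is finite. The finiteness of this group does not depend on $S$.

\vskip5pt

(ii) If $R(F'^{\,\cyc})$ is finite, then $R(F_\infty)$ is cotorsion over $\F_p[[G]]$.
\end{lemma}

\begin{proof} (i) The field $F'^{\,\cyc}$ has finitely many places above each finite place of $F_0$. At a place not above $p$, the local $H^1$ of $E[p]$ is finite. So the classes in $R(F'^{\,\cyc})$ which are trivial at the places above $S$ prime to $p$ form a subgroup of finite index. For the same reason, enlarging $S$ changes $R(F'^{\,\cyc})$ by a finite group.

At a place above $p$, the Kummer image is the image of the cohomology of the formal group \cite[\S4]{CG}. So this subgroup maps, with finite kernel, to the finite group $\Sel_{p^\infty}(E/F'^{\,\cyc})[p]$.

\vskip5pt

(ii) Put $H=\Gal(F_\infty/F'^{\,\cyc})$. This group and its decomposition groups are compact $p$-adic Lie groups, so their cohomology with finite coefficients is finite. By inflation and restriction, $R(F_\infty)^H$ is finite. By Nakayama's lemma, the dual of $R(F_\infty)$ is finitely generated over $\F_p[[H]]$. As $\dim H<\dim G$, it is torsion over $\F_p[[G]]$.
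\end{proof}

\subsection{The module of normalized cocycles}

\begin{para}\label{cocycles} For each prime $\frp\mid p$ of $F$ fix a decomposition group $\cG_\frp=\Gal(\overline F_\frp/F_\frp)\to\cG$. Let $x_\frp\in T_pE=\Z_p^2$ generate the Tate module of the formal group. Fix an element $\tau_\frp$ of the inertia group on which the cyclotomic character $\chi$ is non-trivial. Its eigenvalues on $V$ are $1$ and $\chi(\tau_\frp)\in1+p\Z_p$. Fix also one prime $\frp_0\mid p$.

For a $\La$-module $A$ which is finitely generated, or discrete and $p$-primary, consider the tuples $(c,(u_\frp))$ consisting of a continuous cocycle $c:\cG\to A$ and elements $u_\frp\in A$. Put
$$c_\frp(\tau)=c(\tau)-(\tau-1)u_\frp\qquad(\tau\in\cG_\frp)\;.$$
We call a tuple {\it normalized} if $u_{\frp_0}=0$ and $c_\frp(\tau_\frp)=0$ for all $\frp$.

Cocycles are represented by the completed tensor product of $\La$ with the augmentation ideal of $\Z_p[[\cG]]$. This $\La$-module is finitely generated, because $H^1(\cG,\F_p)$ is finite. Hence there is a finitely generated $\La$-module $M$ such that $\Hom_\La(M,A)$ is the group of normalized tuples.

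As elements $y_i\in M$ we take the universal values $c_\frp(\tau)$, where $\tau$ runs through a finite set of topological generators of $\cG_\frp$. The corresponding vector $x_i$ is $x_\frp$. We let $a=2$ and $b=1$, and we let $B_D$ be the column of coefficients of a primitive linear form on $\Z_p^2$ which kills $x_D$. This defines $Q$ and $\Sol(k,w,m)$, with $\sigma=1/2$.
\end{para}

\begin{prop}\label{torsion} (i) If $R(F_\infty)$ is cotorsion over $\F_p[[G]]$, then $Q$ is a torsion $\La$-module.

\vskip5pt

(ii) If $R(P_\infty)$ is cotorsion over $\F_p[[G/G\cap Z]]$, then $Q_\omega$ is torsion for every $\omega\in\Z_p$.
\end{prop}

\begin{proof} Put $\Gamma=K$ in case (i) and $\Gamma=K/Z$ in case (ii). Let $A$ be the space of continuous functions $\Gamma\to\F_p$, with its two commuting actions of $\Gamma$. Then $\Hom_\La(Q,A)$ is the dual of $Q/p$ in case (i), and of $Q_\omega/p$ in case (ii). The rank of a module is at most the rank of its reduction modulo $p$. So it suffices to show that $\Hom_\La(Q,A)$ is cotorsion.

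The group $\cG$ acts trivially on $E[p]$, so $A^2=A\otimes E[p]$. By the choice of the $B_D$, the group $\Hom_\La(Q,A)$ consists of the normalized tuples with values in $A\otimes E[p]$ for which each $c_\frp$ has values in $A\otimes x_\frp$. Taking the class of $c$ gives a map
$$\Hom_\La(Q,A)\lra\ker\Big(H^1(\cG,A\otimes E[p])\to\bigoplus_\frp H^1(\cG_\frp,A\otimes\widetilde E_\frp[p])\Big)\;.$$
By Shapiro's lemma, the target is induced from $R(F_\infty)$, respectively from $R(P_\infty)$. So it is cotorsion.

If a tuple lies in the kernel, then $c$ is the coboundary of some $u$, and $u-u_\frp$ is fixed by $\tau_\frp$. Since $u_{\frp_0}=0$, these differences determine the tuple. So the kernel is a subquotient of $\bigoplus_\frp(A^{\tau_\frp})^2$. This is cotorsion, because $\tau_\frp$ has infinite order in $\Gamma$.
\end{proof}

\begin{prop}\label{control} Let $j\le0$, $W=\Sym^kV(j)$ and $w=k+2j$. Then
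$$\dim H^1_f(F,W)\le\dim\Sol(k,w,1-j)+2[F:\Q]\;.$$
\end{prop}

\begin{proof} As a representation of $\cG$ we have $W=V_{k,w}\otimes\Q$. The subspace $W_\frp^+=\Fil_{x_\frp}^{1-j}\otimes\Q$ is stable under $\cG_\frp$. We give $\chi$ the Hodge--Tate weight $1$. Then all weights of $W/W_\frp^+$ are at most $0$.

The eigenvalues $\chi(\tau_\frp)^{i+j}$, $0\le i\le k$, of $\tau_\frp$ on $W$ are distinct. By the local dimension formula \cite[3.8.4]{BK},
$$\dim H^1_f(F_\frp,W/W_\frp^+)=\dim H^0(F_\frp,W/W_\frp^+)\le1\;.$$
So it suffices to show that the kernel $\mathcal S$ of
$$H^1(\cG,W)\lra\bigoplus_\frp H^1(F_\frp,W/W_\frp^+)$$
has dimension at most $\dim\Sol(k,w,1-j)+[F:\Q]$.

Let $\widetilde{\mathcal S}$ be the space of all tuples with values in $W$ for which each $c_\frp$ has values in $W^+_\frp$. It surjects onto $\mathcal S$. The space $\Sol(k,w,1-j)$ is the kernel of
$$\widetilde{\mathcal S}\lra W\oplus\bigoplus_\frp W^+_\frp\;,\qquad(c,(u_\frp))\mapsto\big(u_{\frp_0},(c_\frp(\tau_\frp))_\frp\big)\;.$$
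Let $u\in W$ and $f_\frp\in W^+_\frp$. The coboundary of $u$, together with the elements $u+f_\frp$, is a tuple in $\widetilde{\mathcal S}$ with trivial class. It is mapped to $(u+f_{\frp_0},((1-\tau_\frp)f_\frp)_\frp)$. These images form a subspace of codimension at most the number of primes $\frp$. This gives the required bound.
\end{proof}

\subsection{The dimension formula}

\begin{thm}\label{thm-selmer} Assume that $R(F_\infty)$ is cotorsion, which is the case under $(\mu)$. There is a finite set $\Sigma_E\subset\Z_p$ such that
$$\dim H^1_f\big(F_0,\Sym^kV(j)\big)=\frac{[F_0:\Q]}2\min\big(k,\max(0,w)\big)+o(k)\;,$$
uniformly for $w=k+2j$ in a compact subset of $\Z_p\setminus\Sigma_E$. If $R(P_\infty)$ is cotorsion as well, one can take $\Sigma_E=\emptyset$.
\end{thm}

\begin{proof} By \ref{residual}, hypothesis $(\mu)$ implies that $R(F_\infty)$ is cotorsion. By \ref{torsion}, theorem \ref{thm-subspace} applies to the data of \ref{cocycles}, and $\Sigma$ is empty under the last assumption. Put $\Sigma_E=\Sigma\cup(2-\Sigma)$ and $W=\Sym^kV(j)$, with $k\ge1$.

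If $w\le1$, then $1-j\ge(k+1)/2$. Restriction embeds $H^1_f(F_0,W)$ into $H^1_f(F,W)$. So \ref{control} and \ref{thm-subspace} show that its dimension is $o(k)$.

Now let $w\ge2$. The representation $W^*(1)=\Sym^kV(1-k-j)$ has parameter $2-w$, so it is covered by the first case. Neither $W$ nor $W^*(1)$ has invariants. Global duality \cite[II.2.2]{FPR} therefore gives
$$\dim H^1_f(F_0,W)-\dim H^1_f(F_0,W^*(1))=[F_0:\Q]\,d^+-\sum_{v\mid\infty}\dim H^0(F_{0,v},W)\;,$$
where $d^+=\min(k+1,k+j)$ is the number of positive Hodge--Tate weights of $W$. The last sum is $\frac12[F_0:\Q](k+1)+O(1)$, and $d^+-\frac{k+1}2=\frac12\min(k,w)+O(1)$.
\end{proof}

\begin{cor} Under the assumptions of \ref{thm-selmer}, one has
$$\dim H^1_f(F_0,V^{\otimes n}(j))=o(2^n)\;,$$
uniformly for $n+2j\le1$ in a compact subset of $\Z_p\setminus\Sigma_E$.
\end{cor}

\begin{proof} The representation is a direct sum of representations $\Sym^kV(j')$ with $k+2j'=n+2j$. For any fixed $k_1$, the summands with $k\le k_1$ have total dimension $o(2^n)$, and their Selmer groups have bounded dimension by \ref{control}. For the other summands we use \ref{thm-selmer}.
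\end{proof}

\section{Examples}\label{examples}

In this section $F_0=\Q$ and $p=5$. We put $F_1=\Q(\mu_5)$ and $F_2=F_1(\sqrt[5]{11})$.

\subsection{The curve \texorpdfstring{$X_1(11)$}{}}

\begin{para}\label{facts} Let $E=X_1(11)$ be the curve $y^2+y=x^3-x^2$, and let $S=\{5,11,\infty\}$. We use the following facts, for which we refer to \cite[ch.~5]{CS} and \cite{Fisher}.

\vskip5pt

(a) $E(\Q)$ contains a point $P$ of order $5$, whose reduction generates $\widetilde E(\F_5)\simeq\Z/5$. The group $\Gal(F_\infty/F_1)$ is pro-$5$.

(b) $E$ has split multiplicative reduction at $11$, and $j(E)=-2^{12}/11$.

(c) $F_2$ is the $5$-division field of a curve isogenous to $E$.

(d) $\Sel_{5^\infty}(E/F_1^{\cyc})=0$.

\vskip5pt

By (a) and (d), hypothesis $(\mu)$ holds. By (c) we have $F_2\subset P_\infty$. The prime $5$ is totally ramified in $F_2$, because $11^4\not\equiv1$ modulo $25$. The prime $11$ splits into four primes $v$ of $F_1$, each of which is totally ramified in $F_2$.

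By (b), the Tate parameter at $11$ is $11u$ with $u\equiv-2^{-12}\equiv8$ modulo $11$. The fifth powers in $\F_{11}^\times$ are $\pm1$. So the Tate parameter is not a fifth power in $F_{2,v}=\Q_{11}(\sqrt[5]{11})$, and $E(F_{2,v})[5]$ is the subgroup $\mu_5$ of the Tate curve. In particular $E(F_2)[5]=\langle P\rangle$.

For a finite extension $\mathcal F$ of $F_1$ in $F_S$, we let $R^0(\mathcal F)\subset R(\mathcal F)$ be the subgroup of classes which are trivial at all primes above $11$.
\end{para}

\begin{lemma}\label{descent} One has $R^0(F_2)=0$.
\end{lemma}

\begin{proof} We first show that a class $x_0\in R(F_1)$ vanishes if it lies in the Kummer image at each $v\mid11$. By \cite[\S4]{CG}, the image of $x_0$ in $H^1(F_1^\cyc,E[5^\infty])$ lies in the Selmer group, so it is zero by (d).

We have $E(F_1^\cyc)[5^\infty]=\langle P\rangle$. Indeed, $E[5]$ is ramified at $11$, so this group is cyclic, and $P$ is not divisible by $5$ in $\widetilde E(\F_5)$. Hence $x_0$ is a linear combination of the Kummer class of $P$ and a homomorphism $\Gal(F_1^\cyc/F_1)\to\langle P\rangle$. In $H^1(\Q_5(\mu_5),\widetilde E[5])$, the first class becomes a nonzero unramified character, and a nonzero class of the second kind becomes a ramified character. Since $x_0\in R(F_1)$, we get $x_0=0$.

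\vskip5pt

Now let $\Delta=\Gal(F_2/F_1)$. As $\Delta$ is a $5$-group, it suffices to show that every $\Delta$-invariant class $x\in R^0(F_2)$ is zero. The group $\Delta$ is its own decomposition group at $5$, and reduction identifies $E(F_2)[5]$ with $\widetilde E[5]$. So the transgression of $x$ in $H^2(\Delta,E(F_2)[5])$ equals that of its local image at $5$, which is zero.

Thus $x$ is the restriction of a class $x_0$ over $F_1$. The local image of $x_0$ at $5$ is inflated from $\Delta$. After modifying $x_0$ by an element of $H^1(\Delta,E(F_2)[5])$, we may therefore assume $x_0\in R(F_1)$.

At $v\mid11$, the class $x_0$ is inflated from $H^1(\Delta,E(F_{2,v})[5])$. So it comes from $H^1(F_{1,v},\mu_5)$ and lies in the Kummer image. By the first part, $x_0=0$.
\end{proof}

\begin{thm}\label{thm-eleven} For $E=X_1(11)$ and $p=5$ one has
$$\dim H^1_f\big(\Q,\Sym^kV(j)\big)=\tfrac12\min\big(k,\max(0,k+2j)\big)+o(k)\;,$$
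uniformly for all $j\in\Z$.
\end{thm}

\begin{proof} By \ref{thm-selmer} and \ref{facts}, it suffices to show that $R(P_\infty)$ is cotorsion. The group $\Gamma=\Gal(P_\infty/F_1)$ is an open pro-$5$ subgroup of ${\rm PGL}_2(\Z_5)$. It is torsion free, because $\sqrt5\notin\Q_5$. So $\F_5[[\Gamma]]$ is a noetherian domain \cite{AB}, and the corank $\rho$ of $R(P_\infty)$ over this ring is an integer. We will show $\rho\le4/5$.

For a finite $\F_5[[\Gamma]]$-module $A$, let $h(A)$ be the dimension of the first cohomology group of the mapping fibre of
$${\rm R}\Gamma(F_S/F_1,A\otimes E[5])\to{\rm R}\Gamma(\Q_5(\mu_5),A\otimes\widetilde E[5])\oplus\bigoplus_{v\mid11}{\rm R}\Gamma(F_{1,v},A\otimes E[5])\;.$$
The function $h$ is subadditive in short exact sequences. For $A=\F_5[\Delta]$, the map on $H^0$ is an injection from a space of dimension $1$ into one of dimension $1+4$. The map on $H^1$ is injective by \ref{descent} and Shapiro's lemma. Hence $h(\F_5[\Delta])=4$.

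Let $\Gamma_n\subset\Gamma$ be the principal congruence subgroup of large level $5^n$. Let $P_n$ be its fixed field and $d_n=[\Gamma:\Gamma_n]$. Since $\Gal(P_n/F_2)$ is a $5$-group, the module $\F_5[\Gamma/\Gamma_n]$ is a successive extension of $d_n/5$ copies of $\F_5[\Delta]$. Therefore
$$\dim R^0(P_n)\le h(\F_5[\Gamma/\Gamma_n])\le\tfrac45\,d_n\;.$$

The decomposition groups in $\Gamma$ at $5$ and $11$ are infinite. So $P_n$ has $o(d_n)$ primes above $5$ and $11$. The following groups have dimension bounded independently of $n$: the group $H^2(\Gamma_n,E[5])$; the first cohomology, with coefficients in $\widetilde E[5]$, of each decomposition group in $\Gamma_n$ above $5$; and the local $H^1$ of $E[5]$ at each prime of $P_n$ above $11$. Inflation and restriction thus give
$$\dim R(P_\infty)^{\Gamma_n}\le\dim R^0(P_n)+o(d_n)\le\tfrac45\,d_n+o(d_n)\;.$$
By Nakayama's lemma, the left hand side is at least the corank of $R(P_\infty)$ over $\F_5[[\Gamma_n]]$, which is $\rho\,d_n$. Hence $\rho=0$.
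\end{proof}

\subsection{An infinite family}

\begin{cor}\label{family} Let $E'/\Q$ be an elliptic curve with good reduction at $5$ such that $E'[5]\simeq X_1(11)[5]$. Then the formula of \ref{thm-selmer} holds for $E'$ and $p=5$, with a finite set $\Sigma_{E'}$. There are infinitely many such curves, with pairwise distinct $j$-invariants.
\end{cor}

\begin{proof} The inertia group at $11$ acts on $E'[5]$ through a group of order $5$. So $E'$ has no complex multiplication. The inertia group at $5$ acts on $E'[5]$ through the sum of the trivial and the cyclotomic character. So $E'$ is ordinary at $5$, and the isomorphism respects the $5$-torsion of the formal groups.

For a common set $S$, the groups $R(F_1^\cyc)$ of the two curves therefore coincide. They are finite by \ref{facts} (d) and \ref{residual} (i). Since $\Gal(\Q(E'[5^\infty])/F_1)$ is pro-$5$, we may apply \ref{residual} (ii) and \ref{thm-selmer} to $E'$.

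By \cite{RS}, the curve $X_1(11)$ is a member of a non-isotrivial family over an open subset of $\bbP^1_\Q$ with constant $5$-torsion. The members whose rational parameter is $5$-adically close to that of $X_1(11)$ have good reduction at $5$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} K. Ardakov and K. A. Brown, {\it Primeness, semiprimeness and localisation in Iwasawa algebras}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{AW13} K. Ardakov and S. Wadsley, {\it On irreducible representations of compact $p$-adic analytic groups}, Ann. of Math. 178 (2013).

\bibitem{AW14} K. Ardakov and S. Wadsley, {\it Verma modules for Iwasawa algebras are faithful}, M\"unster J. Math. 7 (2014).

\bibitem{Ber} P. Berthelot, {\it $\mathscr D$-modules arithm\'etiques II. Descente par Frobenius}, M\'em. Soc. Math. Fr. 81 (2000).

\bibitem{BK} S. Bloch and K. Kato, {\it $L$-functions and Tamagawa numbers of motives}, in: The Grothendieck Festschrift I, Birkh\"auser, 1990.

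\bibitem{Cartan} H. Cartan, {\it Sur les z\'eros des combinaisons lin\'eaires de $p$ fonctions holomorphes donn\'ees}, Mathematica (Cluj) 7 (1933).

\bibitem{CG} J. Coates and R. Greenberg, {\it Kummer theory for abelian varieties over local fields}, Invent. Math. 124 (1996).

\bibitem{CH} J. Coates and S. Howson, {\it Euler characteristics and elliptic curves II}, J. Math. Soc. Japan 53 (2001).

\bibitem{CK} J. Coates and M. Kim, {\it Selmer varieties for curves with CM Jacobians}, Kyoto J. Math. 50 (2010).

\bibitem{CS} J. Coates and R. Sujatha, {\it Galois cohomology of elliptic curves}, Tata Institute Lectures on Mathematics 88, Narosa, 2000.

\bibitem{DR} B. Dwork and P. Robba, {\it Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. 259 (1980).

\bibitem{Fisher} T. Fisher, {\it Descent calculations for the elliptic curves of conductor 11}, Proc. London Math. Soc. 86 (2003).

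\bibitem{FPR} J.-M. Fontaine and B. Perrin-Riou, {\it Autour des conjectures de Bloch et Kato: cohomologie galoisienne et valeurs de fonctions $L$}, in: Motives, Proc. Sympos. Pure Math. 55, Part 1, 1994.

\bibitem{Fu} W. Fu, {\it Sharp bounds for multiplicities of Bianchi modular forms}, Ann. of Math. 200 (2024).

\bibitem{GV} R. Greenberg and V. Vatsal, {\it On the Iwasawa invariants of elliptic curves}, Invent. Math. 142 (2000).

\bibitem{Harris} M. Harris, {\it $p$-adic representations arising from descent on abelian varieties}, Compositio Math. 39 (1979); correction, ibid. 121 (2000).

\bibitem{HPSS} C. Huyghe, D. Patel, T. Schmidt and M. Strauch, {\it $\mathscr D^\dagger$-affinity of formal models of flag varieties}, Math. Res. Lett. 26 (2019).

\bibitem{Kap} I. Kaplansky, {\it The Weierstrass theorem in fields with valuations}, Proc. Amer. Math. Soc. 1 (1950).

\bibitem{Kato} K. Kato, {\it $p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).

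\bibitem{NT} J. Newton and J. A. Thorne, {\it Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).

\bibitem{Osgood} C. F. Osgood, {\it Sometimes effective Thue--Siegel--Roth--Schmidt--Nevanlinna bounds, or better}, J. Number Theory 21 (1985).

\bibitem{RS} K. Rubin and A. Silverberg, {\it Families of elliptic curves with constant mod $p$ representations}, in: Elliptic curves, modular forms, and Fermat's last theorem, International Press, 1995.

\bibitem{ST} P. Schneider and J. Teitelbaum, {\it Banach space representations and Iwasawa theory}, Israel J. Math. 127 (2002).

\bibitem{Serre} J.-P. Serre, {\it Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.

\bibitem{Steinmetz} N. Steinmetz, {\it Eine Verallgemeinerung des zweiten Nevanlinnaschen Hauptsatzes}, J. Reine Angew. Math. 368 (1986).

\end{thebibliography}

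\end{document}
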